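\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks,linkcolor=purple,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\poly}{poly}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
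\newcommand{\Low}{\mathsf{Low}}
\newcommand{\Stop}{\mathsf{Stop}}

\title{Fooling Read-Once Branching Programs in Any Order\\ with Nearly $\log^2 n$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study pseudorandom generators for read-once branching programs whose reading order is not known to the generator. For polynomial-size programs in a known order, Nisan's generator uses $O(\log^2 n)$ random bits. For an unknown order, the best seed length has been the $O(\log^3 n)$ of Forbes and Kelley (2018).

We construct an explicit generator with seed length $O(\log^2 n\cdot(\log\log n)^2)$ and polynomially small error for all polynomial-size read-once branching programs, including those that choose their order adaptively. This matches the known-order bound up to $\log\log n$ factors. The main step is a pseudorandom restriction that fixes half of the variables, preserves the acceptance probability of every such program, and uses only $O(\log n\cdot(\log\log n)^2)$ bits. Its values are produced by hashing repeatedly into fewer and fewer buckets. This approach was developed for sums and products of scalars, and we show that it also works for products of matrices.
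\end{abstract}

\section{Introduction}\label{sec:intro}

Pseudorandom generators (PRGs) for read-once branching programs are the standard way to replace a random string, or a random hash function, in a computation with little memory. The classical generators of Nisan \cite{Nis92} and of Impagliazzo, Nisan and Wigderson \cite{INW94} assume that their output is read from left to right. Many tests do not read it this way. A hash function, for instance, is evaluated in whatever order its keys arrive. We consider the general model, in which the order is arbitrary.

\begin{definition}
A \emph{read-once branching program} (ROBP) of size $s$ on $n$ variables is a directed acyclic graph with $s$ nodes, among them a start node and an accepting sink. Every non-sink $v$ has a label $\var(v)\in[n]$ and two outgoing edges, marked $+1$ and $-1$, whose endpoints may coincide. No directed path contains two nodes with the same label.

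On input $x\in\{\pm1\}^n$, a walk leaves each non-sink $v$ by the edge marked $x_{\var(v)}$. The program outputs $f(x)=1$ if the walk from the start node reaches the accepting sink, and $f(x)=0$ otherwise. A generator $G:\{0,1\}^d\to\{\pm1\}^n$ \emph{$\eps$-fools} $f$ if $|\E f(G(U))-\E f(U)|\le\eps$, where $U$ denotes a uniform string.
\end{definition}

A program of width $w$ that reads the variables in a fixed but unknown order is an ROBP of size $O(nw)$. The definition also lets the next variable depend on the current state.

Nisan's generator has seed length $O(\log^2 n)$ for polynomial size and error, but it can fail when its output is permuted \cite{Tzu09}. The generator of Nisan and Zuckerman \cite{NZ96} does tolerate reordering. Chen, Huang and Li \cite{CHL25} recently used this property to build min-wise hash families of polynomial size and almost polynomially small error, and they asked for further uses of it. However, a logarithmic seed of the Nisan--Zuckerman generator gives only polylogarithmically many bits. Their work therefore points to a basic question: what does it cost to allow every order when the output is polynomially long?

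The best answer so far is due to Forbes and Kelley \cite{FK18}, whose seed length is $O(\log(nw/\eps)\log^2 n)$. Chen, Lyu, Tal and Wu \cite{CLTW23} obtained $O(\log^2(nw/\eps)\log n)$ for adaptive orders. Both bounds are $O(\log^3 n)$ for polynomial width, a factor of $\log n$ above Nisan's. The construction of \cite{FK18} has $O(\log n)$ rounds, each of which fixes half of the variables with an $O(\log n)$-wise independent string. The obvious saving would be to use a small-bias string in each round. Derksen, Ivanov, Lee and Viola \cite{DILV24} ruled this out: for small-space tests, small bias with noise does no better than bounded independence.

\subsection{Our Results}

We remove the extra logarithm, up to $\log\log$ factors. Throughout, $n\ge4$, $s\ge 1$, $0<\eps<1$ and $L:=\log(ns/\eps)$.

\begin{theorem}\label{thm:main}
There is an explicit generator that $\eps$-fools every ROBP of size $s$ on $n$ variables and has seed length
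\[
O(L\log L\cdot\log n\log\log n).
\]
For $s,1/\eps\le\poly(n)$, this is $O(\log^2 n\cdot(\log\log n)^2)$.
\end{theorem}

To our knowledge, no seed length $o(\log^3 n)$ was known for polynomial width, even for a fixed unknown order and constant error.

The saving comes from a single round. We write a restriction as a vector $z\in\{-1,0,1\}^n$ whose zeros are the free variables, and we write $f(z)$ for the acceptance probability when the free variables are uniform.

\begin{theorem}\label{thm:restriction}
There is an explicit random restriction $z$, sampled with $O(L\log L\cdot\log\log n)$ bits, that fixes each variable with probability $\frac12\pm\frac{\eps}{n^2}$ and satisfies
\[
|\E f(z)-\E f(U)|\le\eps
\]
for every ROBP $f$ of size $s$. The inequality also holds if the set of fixed variables is replaced by an independent, uniformly random set.
\end{theorem}

For polynomial size and polynomially small error, this seed length is optimal up to the factor $(\log\log n)^2$. Indeed, one of the $2^d$ restrictions given by a $d$-bit seed fixes at least $n/3$ variables. Testing for those values shows that $2^{-d}\le\eps+2^{-n/3}$.

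\begin{corollary}\label{cor:applications}
For any polynomially small error, there are explicit constructions of the following.
\begin{enumerate}
\item A generator with seed length $O(\log^2 n\cdot(\log\log n)^2)$ for read-once formulas on $n$ variables, of any depth, with arbitrary gates of constant fan-in.
\item For any power of two $M\le\poly(N)$, a hash family $h:[N]\to[M]$ with seed length $O(\log^2 N\cdot(\log\log N)^2)$ that fools every ROBP of size $\poly(N)$ whose nodes query values of $h$ and have $M$ outgoing edges.
\end{enumerate}
\end{corollary}

\subsection{Technique Overview}

Take $s,1/\eps\le\poly(n)$. An ROBP is one entry of a bounded matrix function $\Phi$. There are matrices $A_1,\dots,A_n$ such that, with $A(z):=\sum_i z_iA_i$,
\[
\Phi(z)=\sum_{j<k}A(z)^j\,\Phi(0)+A(z)^k\,\Phi(z).
\]
This is a matrix form of the decompositions in \cite{FK18,CLTW23}. If $z$ is a truly random restriction fixing half of the variables, the terms with $1\le j<k$ have mean zero, and the last term has second moment $2^{-k}\poly(n)$. So $k=O(\log n)$ suffices. Matching these moments by $2k$-wise independence costs $\log^2 n$ bits. Since $\Phi$ is bounded, we only need to match them \emph{outside a rare event}, which may depend on the program. We show that this is much cheaper.

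\paragraph{Hashing into buckets.} We hash $m$ variables into $B=\sqrt m$ buckets and put $x_i=\sigma(i)y_{h(i)}$, where $\sigma(i)$ is a sign. Then we generate $y$ in the same way. There are about $\log\log n$ levels. Up to the choice of hash families, this is the generator used by Gopalan, Kane and Meka \cite{GKM14} for tail bounds of linear forms. In our setting it replaces the matrices $A_i$ by their signed sums over buckets.

At one level we can afford about $t$-wise independence, where $B^t=k^{O(k)}$. In the early levels $t$ is far smaller than $k$. After averaging over $y$, the terms of $A(x)^j$ with fewer than $t$ colliding variables have low degree in $(h,\sigma)$, so they cause no trouble. We must show that the other terms have a small sum, although the hash function is not independent enough to compute even their mean.

\paragraph{The first stopping rule.} We read each matrix product from left to right and stop once $t$ variables have collided. The remaining factors form a product of the original kind, so it is enough to show that the stopped prefixes have small norm. A prefix still depends on the buckets of up to $k$ other variables, so it does not yet have low degree.

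\paragraph{The second stopping rule.} The squared norm of a prefix is a sum over two copies of it. A position contributes to the degree only when the copies hold different variables from the same bucket, or when it belongs to one of the few collisions already recorded. Since the copies are aligned, each new collision is visible at a single position. We can therefore cut the doubled product into consecutive pieces with $O(t)$ colliding variables each. Every piece has low degree, and every piece except possibly the last has tiny norm. The Cauchy--Schwarz inequality multiplies these bounds.

\paragraph{Iterating.} After one level the matrices are no longer read-once. We replace that property by a bound on their partial traces. The same one-level estimate shows that squared partial traces behave in expectation almost as they do under truly random hashing. Hence the required independence does not compound from level to level.

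\subsection{Discussion}

Theorem~\ref{thm:main} brings the best bound for arbitrary orders within $(\log\log n)^2$ of Nisan's bound. It does not improve on Nisan's generator in the known order. Nor does it give min-wise hashing with $O(\log N)$ bits and polynomially small error, the case left open by \cite{CHL25}. We mention two questions.
\begin{enumerate}
\item Can the seed length be reduced to $O(\log^2 n)$? One factor of $\log\log n$ is the number of levels. The other comes from summing over partitions of $O(k)$ positions.
\item Can different rounds share their seeds? A single round is now nearly optimal, so a substantial further saving in this framework has to come from the $\log n$ independent repetitions.
\end{enumerate}

\subsection{Related Works}

Generators for unknown orders were introduced by Bogdanov, Papakonstantinou and Wan \cite{BPW11} in order to fool read-once formulas. Impagliazzo, Meka and Zuckerman \cite{IMZ12} achieved seed length $s^{1/2+o(1)}$. Bounds on Fourier growth gave polylogarithmic seeds for small width \cite{RSV13,SVW14,CHRT18}. Using the last of these, \cite{FK18} also obtain seed length $O(w\log(nw/\eps)\log n\log\log n)$, which is better than ours for constant $w$.

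Iterated restrictions originate with Ajtai and Wigderson \cite{AW89}. We use them in the form developed in \cite{GMRTV12,HLV18,FK18}, and our passage from one round to a generator is that of \cite{FK18}.

One level of our hashing is a CountSketch \cite{CCF04}. Repeated dimension reduction with gradually increasing independence appears in \cite{KMN11,CRSW13,GKM14,GKM18}. Truncating a product outside a rare event is central to the generators for combinatorial rectangles in \cite{GMRTV12,GY14}, on which \cite{CHL25} builds. Those arguments rely on inequalities for symmetric polynomials of commuting variables, and our stopping rules take the place of these inequalities. The principle that low-order terms on all subintervals control the high-order terms of a noncommutative product is also familiar from rough paths \cite{Lyo98}.

For $k$-min-wise hashing with $k=\Theta(\log N)$, a question of \cite{CHL25} was answered by Wang \cite{Wan26}. A recent preprint announces $\mathsf{L}=\mathsf{BPL}$ \cite{Ope26}. That equality is not known to imply a generator, and we do not use it.

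\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:generator} gives the construction and derives our results from a moment estimate for iterated hashing. Section~\ref{sec:iterated} reduces that estimate to one level of hashing, which is analyzed in Section~\ref{sec:level}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations.} Logarithms have base two, $\one(\cdot)$ is an indicator, and $\odot$ is the coordinatewise product. The letter $U$ stands for the uniform distribution on the relevant domain. A generator is \emph{explicit} if each output coordinate can be computed in time polynomial in the seed length.

A \emph{word} on a finite set $J$ is an element $\bi\in[m]^J$. Its \emph{letters} are the distinct values it takes, and its \emph{pattern} is the partition of $J$ into its level sets. A word is \emph{even} if every letter occurs an even number of times. For functions $h:[m]\to[B]$ and $\sigma:[m]\to\{\pm1\}$, we write $h(\bi):=(h(i_a))_{a\in J}$ and $\sigma(\bi):=\prod_{a\in J}\sigma(i_a)$. A letter of $\bi$ \emph{collides} if another letter of $\bi$ has the same image under $h$.

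\paragraph{Arrays.} For a real array of any order, $\|\cdot\|$ is the square root of the sum of its squared entries, and $\langle\cdot,\cdot\rangle$ is the corresponding inner product. For matrices this is the Frobenius norm. We use the following standard form of the Cauchy--Schwarz inequality.

\begin{fact}\label{fact:network}
Let $F_1,\dots,F_d$ be arrays, each indexed by a set of variables. Let $Y$ be a set of variables, each of which indexes at least two of the arrays. Then the array $\sum_Y F_1\cdots F_d$, indexed by the remaining variables, has norm at most $\prod_e\|F_e\|$.
\end{fact}

\begin{proof}
For $d=1$ the set $Y$ is empty. For $d=2$, write the arrays as $F_1(y,z,a)$ and $F_2(y,z,b)$, where $z$ collects the shared variables outside $Y$. Then
\[
\sum_{z,a,b}\Big(\sum_yF_1(y,z,a)F_2(y,z,b)\Big)^2\le\sum_z\|F_1(\cdot,z,\cdot)\|^2\|F_2(\cdot,z,\cdot)\|^2\le\|F_1\|^2\|F_2\|^2.
\]
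For larger $d$, multiply $F_1$ and $F_2$, sum over the variables of $Y$ that index no other array, and use induction.
\end{proof}

\paragraph{Pseudorandomness.} A random function $\omega$ on $[m]$ is \emph{$q$-wise independent} if its values at any $q$ or fewer distinct points are independent and uniform. Suppose that $m$ and the size of the range are powers of two, and that the range has size at most $m$. Then a random polynomial of degree less than $q$ over $\mathbb F_m$ gives such a function explicitly from $q\log m$ bits.

A function of $\omega$ has \emph{degree at most $d$} if it is a sum of terms, each depending only on the values of $\omega$ on a fixed set of at most $d$ points. If $d\le q$, its mean under a $q$-wise independent $\omega$ equals its mean under $U$.

A string $T\in\{0,1\}^n$ is \emph{$\beta$-biased} if every nontrivial parity character has mean at most $\beta$ in absolute value. Such strings can be generated explicitly from $O(\log(n/\beta))$ bits \cite{NN93,AGHP92}. By Fourier expansion, any $j$ coordinates take prescribed values with probability $2^{-j}\pm\beta$.

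\section{A Generator for Arbitrary Orders}\label{sec:generator}

We first describe the string $D$ that supplies the values in one round. The constant $C$ is the one in Lemma~\ref{lem:level}.

\begin{tcolorbox}
\textbf{Iterated Hashing: length $n$ and parameter $\Lambda\ge n$}
\begin{enumerate}
\item Set $R:=\Lambda^{14}$, $r:=\lceil\log\log n\rceil$, and $m_\ell:=2^{2^{r-\ell}}$ for $0\le\ell\le r$. Thus $m_0\ge n>m_1$, $m_{\ell-1}=m_\ell^2$ and $m_r=2$.
\item Independently for each $\ell\in[r]$, sample a $C\lceil\log R/\log m_\ell\rceil$-wise independent function
\[
\omega_\ell=(h_\ell,\sigma_\ell):[m_{\ell-1}]\to[m_\ell]\times\{\pm1\}.
\]
\item Sample a uniform $x^{(r)}\in\{\pm1\}^2$. For $\ell=r,\dots,1$, put $x^{(\ell-1)}_i:=\sigma_\ell(i)\,x^{(\ell)}_{h_\ell(i)}$.
\item Let $D$ consist of the first $n$ coordinates of $x^{(0)}$.
\end{enumerate}
\end{tcolorbox}

Level $\ell$ uses at most $2C(\log R+\log m_\ell)=O(\log\Lambda)$ bits. Hence $D$ is explicit and has seed length $O(\log\Lambda\cdot\log\log n)$.

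\begin{tcolorbox}
\textbf{The Generator: length $n$, size $s$ and error $\eps$}
\begin{enumerate}
\item Set $k:=\lceil8L\rceil$, $\Lambda:=(4k)^{2k}$ and $p:=2\lceil\log n\rceil+2$.
\item A \emph{round} is the restriction $z:=T\odot D$, where $D$ is as above and $T\in\{0,1\}^n$ is an independent $2^{-k}$-biased string.
\item Sample $p$ independent rounds. Each variable takes its value from the first round that fixes it.
\item Fill the remaining variables from an independent $k$-wise independent string.
\end{enumerate}
\end{tcolorbox}

The analysis rests on two lemmas. For matrices $A_1,\dots,A_n$ and $\bi\in[n]^j$, write
\[
A_{\bi}:=A_{i_1}\cdots A_{i_j},\qquad A(x):=\sum_i x_iA_i.
\]
We call the matrices \emph{read-once} if $A_{\bi}=0$ whenever $\bi$ repeats a letter. The first lemma is our main technical result. It is proved in Sections~\ref{sec:iterated} and~\ref{sec:level}.

\begin{lemma}\label{lem:moments}
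Let $A_1,\dots,A_n$ be read-once real $W\times W$ matrices. Let $k\ge1$ and $\Lambda\ge\max\{n,W,(4k)^{2k}\}$, and suppose that $\sum_{\bi\in[n]^j}\|A_{\bi}\|^2\le\Lambda$ for all $j\in[k]$. Then there is an event $\cG$ on the seed of $D$, of probability at least $1-1/\Lambda$, such that for all $j\in[k]$,
\[
\big\|\E[\one(\cG)A(D)^j]\big\|\le\frac1\Lambda
\qquad\text{and}\qquad
\E\big[\one(\cG)\|A(D)^j\|^2\big]\le\E\|A(U)^j\|^2+\frac1\Lambda.
\]
\end{lemma}

The second lemma puts an ROBP into this form.

\begin{lemma}\label{lem:matrices}
For every ROBP $f$ of size $s$, there are read-once $s\times s$ matrices $A_1,\dots,A_n$ and an $s\times s$ matrix $\Phi(x)$ of multilinear polynomials with the following properties.
\begin{enumerate}
\item One entry of $\Phi$ agrees with $f$ on $\{-1,0,1\}^n$, and $\|\Phi(x)\|\le s$ on $[-1,1]^n$.
\item For every $k\ge1$, $\ \Phi(x)=\sum_{j=0}^{k-1}A(x)^j\Phi(0)+A(x)^k\Phi(x)$.
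\item For every $j\ge1$, $\ \E\|A(U)^j\|^2\le s^4$ and $\sum_{\bi\in[n]^j}\|A_{\bi}\|^2\le s^4$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:restriction}}

A round uses $O(k\log k\cdot\log\log n)$ bits and fixes each variable with probability $\frac12\pm2^{-k}$. Since $2^k\ge(ns/\eps)^8$, these bounds are as claimed, and $\Lambda\ge4^k\ge\max\{n,s^4\}$.

Take $A$ and $\Phi$ from Lemma~\ref{lem:matrices}, and fix $T$. The matrices $T_iA_i$ satisfy the hypotheses of Lemma~\ref{lem:moments}. Let $\cG$ be the resulting event. On $\cG$ we expand $\Phi(z)$ by the second property, and outside $\cG$ we use $\|\Phi(z)-\Phi(0)\|\le2s$. With the Cauchy--Schwarz inequality for the last term, this gives
\begin{equation}\label{eq:fixedT}
\Big\|\E_D\Phi(z)-\Phi(0)\Big\|\le\frac{2s}{\Lambda}+\frac{(k-1)s}{\Lambda}+s\Big(\E_U\|A(T\odot U)^k\|^2+\frac1\Lambda\Big)^{1/2}.
\end{equation}

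The polynomial $A(x)^k$ is multilinear and homogeneous of degree $k$. Each of its monomials survives the substitution $x\mapsto T\odot x$ with probability at most $2^{1-k}$. By Parseval's identity,
\[
\E_{T,U}\|A(T\odot U)^k\|^2\le2^{1-k}\,\E\|A(U)^k\|^2\le2^{1-k}s^4.
\]
Average \eqref{eq:fixedT} over $T$ and use the concavity of the square root. As $f(0)=\E f(U)$, we get
\begin{equation}\label{eq:round}
|\E f(z)-\E f(U)|\le s2^{-k}+s\sqrt{3\cdot2^{-k}s^4}\le3s^32^{-k/2}\le3\eps/n^4.
\end{equation}
A uniform $T$ is also $2^{-k}$-biased, which gives the last statement of the theorem. \qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:applications}}

Let $Y_a$ be the string obtained from the first $a$ rounds by filling the free variables uniformly. A restriction of an ROBP is an ROBP of the same size: at each node that reads a fixed variable, send both edges to the prescribed successor. So we may condition on the first $a-1$ rounds and apply \eqref{eq:round}. This gives $|\E f(Y_a)-\E f(Y_{a-1})|\le3\eps/n^4$.

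The probability that some $k$ variables stay free in all $p$ rounds is at most
\[
n^k2^{(1-k)p}\le(n2^{-p/2})^k\le2^{-k}.
\]
If fewer than $k$ stay free, the last step fills them uniformly. Since $p\le2n$, the total error is at most $6\eps/n^3+2^{-k}\le\eps$. The seed length is $O(p\cdot k\log k\cdot\log\log n+k\log n)$. This proves Theorem~\ref{thm:main}.

A read-once formula of constant fan-in is computed by an ROBP of polynomial width in some order \cite{BPW11}. This gives the first part of the corollary. For the second, write $h$ as a string of $N\log M$ bits and replace each query node by a binary tree of depth $\log M$. The program remains read-once, and its size grows by a factor of at most $M$. \qed

\subsection{Proof of Lemma~\ref{lem:matrices}}

Give the edge marked $b\in\{\pm1\}$ leaving $v$ the weight $(1+bx_{\var(v)})/2$. Let $P(x)=P_0+\sum_{i=1}^n x_iP_i$ be the weighted adjacency matrix, with rows indexed by the tails of edges. It is nilpotent. Define
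\[
\Phi(x):=(I-P(x))^{-1},\qquad\Phi_0:=\Phi(0),\qquad A_i:=\Phi_0P_i.
\]

The entry $\Phi(x)_{uv}$ is the total weight of the paths from $u$ to $v$, so it is multilinear. On $\{\pm1\}^n$ it indicates whether the walk from $u$ visits $v$. Its value at $x\in[-1,1]^n$ is the average of this indicator over independent signs with means $x_i$. This proves the first property.

For $i\ge1$, the matrix $P_i$ is supported on edges leaving nodes labeled $i$. A nonzero entry of $A_{\bi}$ thus requires a path through $j$ distinct nodes labeled $i_1,\dots,i_j$. Hence the matrices are read-once. The resolvent identities are
\begin{equation}\label{eq:resolvent}
\Phi(x)=\Phi_0+A(x)\Phi(x)=\Phi_0+\Phi(x)\sum_{i=1}^n x_iP_i\Phi_0.
\end{equation}
Iterating the first one gives the second property. It also shows that $A(x)^j$ is the homogeneous part of degree $j$ of $\Phi(x)(I-P_0)$. The entries of $I-P_0$ lie in $[-1,1]$, so this product has norm at most $s^2$ on the cube. Parseval's identity gives $\E\|A(U)^j\|^2\le s^4$.

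The last bound needs a separate argument, because different paths may read the same variables in different orders. Fix a node $u$, and for $g\in\mathbb R^s$ put $|g|_u^2:=\E[(\Phi(U)g)_u^2]$. For a non-sink $v$, let $\xi_v(x):=\Phi(x)_{uv}\,x_{\var(v)}$. The second identity in \eqref{eq:resolvent} says that
\[
(\Phi(x)g)_u=(\Phi_0g)_u+\sum_v\xi_v(x)\,(P_{\var(v)}\Phi_0g)_v.
\]
Each $\xi_v$ has mean zero, since $\Phi(x)_{uv}$ does not involve $x_{\var(v)}$. They are also pairwise orthogonal. Indeed, if $v\ne v'$ can both be visited, there is a path between them, say from $v$ to $v'$. Then $\xi_v\xi_{v'}$ is $x_{\var(v')}$ times a function of the other variables. Finally, a walk visits at most one node with any given label. Therefore
\[
|g|_u^2=(\Phi_0g)_u^2+\sum_v\E[\Phi(U)_{uv}]\,(P_{\var(v)}\Phi_0g)_v^2=(\Phi_0g)_u^2+\sum_{i=1}^n|P_i\Phi_0g|_u^2.
\]
Applying this identity $j+1$ times yields $\sum_{\bi\in[n]^j}(A_{\bi}\Phi_0g)_u^2\le|g|_u^2$. Let $g$ be column $v$ of $I-P_0$. Then $\Phi_0g$ is the $v$th unit vector and $|g|_u\le s$. Summing over $u$ and $v$ gives $\sum_{\bi}\|A_{\bi}\|^2\le s^4$. \qed

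\section{Moments under Iterated Hashing}\label{sec:iterated}

Hashing destroys the read-once property, so we work with general matrix products and keep track of their partial traces.

A \emph{chain} of length $K$ and width $W$ over $[m]$ is a family $\bA=(A_{a,i})_{a\in[K],i\in[m]}$ of real $W\times W$ matrices. For a nonempty interval $I\subseteq[K]$ and $\bi\in[m]^I$, let $A_I(\bi):=\prod_{a\in I}A_{a,i_a}$, with the factors in increasing order of $a$.

\begin{definition}
A \emph{diagram} $\delta$ on $I$ is a partition of $I$ into blocks, each declared \emph{open} or \emph{closed}, such that every closed block has even size. Let $\bc$ assign a value $c_b\in[m]$ to each open block $b$. A word \emph{fits} $(\delta,\bc)$ if it is constant on every block and equals $c_b$ on each open block $b$. Define
\[
A_\delta(\bc):=\sum_{\bi\text{ fits }(\delta,\bc)}A_I(\bi),\qquad\cN(\bA):=\max_{I,\delta}\|A_\delta\|.
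\]
Here $A_\delta$ is an array indexed by $\bc$ and by two matrix indices.
\end{definition}

For a subinterval $I'\subseteq I$, the \emph{restriction} $\delta|_{I'}$ has the nonempty sets $b\cap I'$ as its blocks. Such a block is closed exactly when $b$ is closed and $b\subseteq I'$. Thus $\delta|_{I'}$ is again a diagram.

An \emph{even weight} on $[m]^J$ is a function $\Gamma:[m]^J\to[-1,1]$ that depends only on the pattern of a word and vanishes on words that are not even. When $J$ is an interval $I$, we write $\Gamma[\bA]:=\sum_{\bi}\Gamma(\bi)A_I(\bi)$. The quantity $\cN(\bA)$ controls all sums of this kind.

\begin{lemma}\label{lem:weights}
Let $\Gamma$ be an even weight on $[m]^J$, and put $\gamma:=|J|^{2|J|}\max|\Gamma|$.
\begin{enumerate}
\item We can write $\Gamma(\bi)=\sum_\pi\beta_\pi\one(\bi\text{ is constant on each block of }\pi)$, where $\pi$ ranges over the partitions of $J$ into blocks of even size and $\sum_\pi|\beta_\pi|\le\gamma$.
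\item If $J$ is the disjoint union of copies of intervals $I_1,\dots,I_d$, then
\[
\Big\|\sum_{\bi^1,\dots,\bi^d}\Gamma(\bi^1,\dots,\bi^d)\,A_{I_1}(\bi^1)\otimes\cdots\otimes A_{I_d}(\bi^d)\Big\|\le\gamma\,\cN(\bA)^d.
\]
\end{enumerate}
\end{lemma}

Given $\omega=(h,\sigma):[m]\to[B]\times\{\pm1\}$, the \emph{hashed chain} $\bA^\omega$ over $[B]$ is
\[
A^\omega_{a,c}:=\sum_{i:\,h(i)=c}\sigma(i)A_{a,i}.
\]
For an even weight $\Gamma$ on $[B]^J$, define $\Gamma^\downarrow(\bi):=\E_{\omega\sim U}[\sigma(\bi)\Gamma(h(\bi))]$. This is an even weight on $[m]^J$, because $\E\sigma(\bi)=\one(\bi\text{ is even})$ and the law of $h(\bi)$ depends only on the pattern of $\bi$. Expanding the products gives
\begin{equation}\label{eq:true}
\E_{\omega\sim U}\Gamma[\bA^\omega]=\Gamma^\downarrow[\bA].
\end{equation}
The next lemma says that limited independence reproduces \eqref{eq:true} outside a rare event.

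\begin{lemma}\label{lem:level}
There is an absolute integer constant $C$ with the following property. Let $\bA$ be a chain of length $K$ and width $W$ over $[m]$. Let $B\ge2$, $m\le B^2$ and $R\ge\max\{\cN(\bA),W,(2K)^K\}$. Let $\omega:[m]\to[B]\times\{\pm1\}$ be $C\lceil\log R/\log B\rceil$-wise independent. Then there is an event $\cE$ of probability at least $1-1/R$ such that, for every interval $I$ and every even weight $\Gamma$ on $[B]^I$,
\[
\big\|\E\big[\one(\cE)\,\Gamma[\bA^\omega]\big]-\Gamma^\downarrow[\bA]\big\|\le1/R.
\]
\end{lemma}

We derive Lemma~\ref{lem:moments} from these two lemmas and then prove Lemma~\ref{lem:weights}. Section~\ref{sec:level} proves Lemma~\ref{lem:level}.

\subsection{Proof of Lemma~\ref{lem:moments}}

Pad $A_1,\dots,A_n$ with zero matrices to obtain a family $A^{(0)}$ indexed by $[m_0]$. Let $A^{(\ell)}$ be the result of hashing $A^{(\ell-1)}$ by $\omega_\ell$. By construction, $A(D)=A^{(r)}(x^{(r)})$. We regard each $A^{(\ell)}$ as a chain of length $k$ with the same matrices at every position, and we put $\nu_\ell:=\max\{1,\cN(A^{(\ell)})\}$.

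\paragraph{The doubled chain.} Let $\bA^{(\ell)}$ be the chain of length $2k$ that has the transposes of the matrices $A^{(\ell)}_i$ at its first $k$ positions and the matrices themselves at its last $k$. We claim that
\[
\cN(\bA^{(\ell)})\le\nu_\ell^2.
\]
A diagram within one half gives norm at most $\nu_\ell$, since transposition only reverses the diagram. A diagram that meets both halves gives a product of the arrays of its two restrictions, summed over the middle matrix index and the closed blocks that meet both halves. Fact~\ref{fact:network} then applies.

For $j\in[k]$ and an even weight $Q$ on $[m_\ell]^j\times[m_\ell]^j$, write
\[
Q\langle A^{(\ell)}\rangle:=\sum_{\bi,\bi'}Q(\bi,\bi')\,\langle A^{(\ell)}_{\bi},A^{(\ell)}_{\bi'}\rangle.
\]
After the first word is reversed, this is the trace of $Q[\bA^{(\ell)}]$ on the middle $2j$ positions. Call $Q$ \emph{positive} if it is positive semidefinite as a matrix. In that case $Q\langle A^{(\ell)}\rangle\ge0$. Also $Q^\downarrow$ is positive, being an average of positive semidefinite matrices.

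\paragraph{The good event.} We define events $\cG_\ell$ that depend on $\omega_1,\dots,\omega_\ell$. Let $\cG_0$ be the whole space, and for $\ell<r$ put $\cB_\ell:=\cG_\ell\cap\{\nu_\ell^2>R\}$. For each outcome in $\cG_\ell\setminus\cB_\ell$, Lemma~\ref{lem:level} applies to $\bA^{(\ell)}$ and $\omega_{\ell+1}$ with $K=2k$. Let $\cG_{\ell+1}$ be the event that $\cG_\ell\setminus\cB_\ell$ holds and that $\omega_{\ell+1}$ lies in the event given by the lemma. Finally, let $\cG:=\cG_r$.

\paragraph{Second moments.} For positive $Q$, Lemma~\ref{lem:level} and the nonnegativity of $Q^\downarrow\langle A^{(\ell)}\rangle$ on $\cB_\ell$ give
\[
\E\big[\one(\cG_{\ell+1})\,Q\langle A^{(\ell+1)}\rangle\big]\le\E\big[\one(\cG_\ell)\,Q^\downarrow\langle A^{(\ell)}\rangle\big]+W/R.
\]
Write $Q^{\downarrow\ell}$ for the result of applying $\downarrow$ exactly $\ell$ times. By induction, every positive $Q$ over $[m_\ell]$ satisfies
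\begin{equation}\label{eq:second}
\E\big[\one(\cG_\ell)\,Q\langle A^{(\ell)}\rangle\big]\le Q^{\downarrow\ell}\langle A^{(0)}\rangle+\ell W/R.
\end{equation}
In a nonzero term of $Q^{\downarrow\ell}\langle A^{(0)}\rangle$, neither word repeats a letter and the pair is even. So $\bi'$ is a rearrangement of $\bi$. Using $|\langle X,Y\rangle|\le(\|X\|^2+\|Y\|^2)/2$, we see that the right side of \eqref{eq:second} is at most $k!\,\Lambda+1\le\Lambda^2$.

For a diagram $\delta$ on $[j]$, we have $\|A^{(\ell)}_\delta\|^2=Q_\delta\langle A^{(\ell)}\rangle$, where
\[
Q_\delta(\bi,\bi'):=\sum_{\bc}\one(\bi\text{ fits }(\delta,\bc))\,\one(\bi'\text{ fits }(\delta,\bc))\in\{0,1\}.
\]
This is a positive even weight, since closed blocks have even size and open blocks appear twice. There are at most $k(2k)^k\le\Lambda/2$ diagrams on the intervals $[1],\dots,[k]$. Hence $\E[\one(\cG_\ell)\nu_\ell^2]\le\Lambda^3$, which implies
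\begin{equation}\label{eq:bad}
\Pr[\cB_\ell]\le\Lambda^3/R,\qquad\E[\one(\cB_\ell)\,\nu_\ell]\le\Lambda^3/\sqrt R.
\end{equation}
Since $r\le\Lambda$ and $R=\Lambda^{14}$, the event $\cG$ fails with probability at most $r(\Lambda^3+1)/R\le1/\Lambda$.

\paragraph{First moments.} Let $\Gamma$ be an even weight on $[m_{\ell+1}]^j$, where $j\in[k]$. Lemma~\ref{lem:weights} gives $\|\Gamma^\downarrow[A^{(\ell)}]\|\le\Lambda\nu_\ell$. By Lemma~\ref{lem:level} and \eqref{eq:bad},
\begin{equation}\label{eq:first}
\Big\|\E\big[\one(\cG_{\ell+1})\,\Gamma[A^{(\ell+1)}]\big]-\E\big[\one(\cG_\ell)\,\Gamma^\downarrow[A^{(\ell)}]\big]\Big\|\le\frac1R+\frac{\Lambda^4}{\sqrt R}\le\frac2{\Lambda^3}.
\end{equation}

Now let $\Gamma$ be the indicator of the even words of length $j$, and let $Q$ be the indicator of the even pairs of words of length $j$. The operation $\downarrow$ maps each of them to the same indicator over the larger alphabet. Moreover, $Q$ is positive, as it is the Gram matrix of the monomials in uniform signs. Averaging over $x^{(r)}$, which is independent of the hash functions, gives
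\[
\E_{x^{(r)}}A(D)^j=\Gamma[A^{(r)}],\qquad\E_{x^{(r)}}\|A(D)^j\|^2=Q\langle A^{(r)}\rangle.
\]
An even word repeats a letter, so $\Gamma[A^{(0)}]=0$. Summing \eqref{eq:first} over the levels therefore gives $\|\E[\one(\cG)A(D)^j]\|\le2r/\Lambda^3\le1/\Lambda$. Also $Q\langle A^{(0)}\rangle=\E\|A(U)^j\|^2$ and $rW/R\le1/\Lambda$, so \eqref{eq:second} gives the second inequality. \qed

\subsection{Proof of Lemma~\ref{lem:weights}}

By M\"obius inversion in the partition lattice, the indicator that $\bi$ has pattern $\pi_0$ is a linear combination of the indicators that $\bi$ is constant on the blocks of $\pi$, over the coarsenings $\pi$ of $\pi_0$. If the blocks of $\pi$ merge $d_1,d_2,\dots$ blocks of $\pi_0$, the coefficient has absolute value $\prod_e(d_e-1)!$. These absolute values sum to $|\pi_0|!$, as one sees by counting permutations according to their cycles. There are at most $|J|^{|J|}$ patterns, and a coarsening of a partition into even blocks has even blocks. This proves the first part.

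For the second part, it suffices to bound the contribution of one $\pi$ by $\cN(\bA)^d$. Restrict $\pi$ to each $I_e$, and declare a block open if it meets another of the copies. This gives diagrams $\delta_1,\dots,\delta_d$. The contribution of $\pi$ is the product of the arrays $A_{\delta_e}$, summed over the values on the open blocks. Each such value indexes at least two arrays, so Fact~\ref{fact:network} applies. \qed

\section{One Level of Hashing}\label{sec:level}

In this section we prove Lemma~\ref{lem:level}. Fix $\bA$, $B$ and $R$ as in its statement. Then $R\ge2$, and all quantities of the form $(2K)^{O(K)}$ or $W^{O(1)}$ are $R^{O(1)}$. Every implicit constant below is absolute.

We begin with a second moment bound for truly random hashing. Let $I$ be an interval, and let $J$ consist of one or two copies of $I$. For a word $\bw$ on $J$, let $A_J(\bw)$ be $A_I(\bi)$ if $\bw=\bi$, and $A_I(\bi)\otimes A_I(\bi')$ if $\bw=(\bi,\bi')$.

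\begin{claim}\label{clm:second}
Let $\psi(\bw,h)\in\{0,1\}$ be determined by the patterns of $\bw$ and $h(\bw)$. Let $u\ge0$ be an integer, and suppose that $\psi$ vanishes unless at least $u$ letters of $\bw$ collide. For $V\subseteq J$, define the array
\[
X(\bv):=\sum_{\bw:\ \bw_V=\bv}\psi(\bw,h)\,\sigma(\bw)\,A_J(\bw),\qquad\bv\in[m]^V.
\]
Then $\E_{\omega\sim U}\|X\|^2\le R^{O(1)}B^{-u/2}$.
\end{claim}

Next we define the first stopping rule. For a diagram $\delta$ on $I$, expanding the hashed matrices gives
\begin{equation}\label{eq:expand}
A^\omega_\delta(\bc)=\sum_{\bi\in[m]^I}\one\big(h(\bi)\text{ fits }(\delta,\bc)\big)\,\sigma(\bi)\,A_I(\bi).
\end{equation}
A block of $\delta$ is \emph{pure} in $\bi$ if $\bi$ is constant on it, and \emph{mixed} otherwise. Let $\kappa(\bi)$ be the number of letters that occur in mixed blocks. In a nonzero term of \eqref{eq:expand}, all of these letters collide. For a prefix of $\bi$, we compute $\kappa$ with respect to the restricted diagram. Extending a prefix by one position increases $\kappa$ by $0$, $1$ or $2$.

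Given an integer $t\ge1$, we define two subsums of \eqref{eq:expand}.
\begin{itemize}
\item $\Low_\delta$ is the sum over the words with $\kappa<t$.
\item $\Stop_\delta$ is the sum over the words with $\kappa\ge t$ whose proper prefixes all have $\kappa<t$.
\end{itemize}
Every word in either sum has $\kappa\le t+1$. The next claim is deterministic.

\begin{claim}\label{clm:stop}
Fix $\omega$. Let $\lambda:=\max\{1,\max_\delta\|\Low_\delta\|\}$ and $\theta:=\max_\delta\|\Stop_\delta\|$, where $\delta$ ranges over the diagrams on all intervals. If $K\theta\le1/2$, then $\|A^\omega_\delta-\Low_\delta\|\le2K\theta\lambda$ for every $\delta$.
\end{claim}

When $\delta$ has many open blocks, $\Low_\delta$ and $\Stop_\delta$ have high degree in $\omega$. The second stopping rule shows that $O(t)$-wise independence nevertheless controls their norms.

\begin{claim}\label{clm:norms}
The following holds for every sufficiently large absolute constant $c_0$. Let $0<\eta<1$ and $B^t\ge R^{c_0}/\eta$, and let $\omega$ be $72t$-wise independent. With probability at least $1-\eta$, every diagram $\delta$ on every interval satisfies
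\[
\|\Low_\delta\|^2\le\frac{R^{c_0}}\eta,\qquad\|\Stop_\delta\|^2\le\frac{R^{c_0}}\eta\,B^{-t/4}.
\]
\end{claim}

\subsection{Proof of Lemma~\ref{lem:level}}

Fix an integer $c_0$ that is valid in Claim~\ref{clm:norms} and is at least the exponent in Claim~\ref{clm:second}. Set
\[
\eta:=R^{-c_0-10},\qquad t:=8(2c_0+16)\lceil\log R/\log B\rceil,\qquad C:=72\cdot8(2c_0+16).
\]
Then $\omega$ is $72t$-wise independent and $B^{t/8}\ge R^{2c_0+16}$. Let $\cE$ be the event in Claim~\ref{clm:norms}. On $\cE$ we have
\[
\theta\lambda\le R^{c_0}\eta^{-1}B^{-t/8}\le R^{-6}.
\]
Since $\lambda\ge1$ and $2K\le R$, Claim~\ref{clm:stop} gives $\|A^\omega_\delta-\Low_\delta\|\le R^{-5}$ on $\cE$.

Now suppose that $\delta$ has no open blocks. A pure block then has even size, so it contributes the sign $+1$ and puts no condition on $h$. Hence $\Low_\delta$ has degree less than $t$, and its first two moments are the same as under $U$. Claim~\ref{clm:second}, with $V=\varnothing$ and with $u=0$ and $u=t$ respectively, gives
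\[
\E\|\Low_\delta\|^2\le R^{c_0},\qquad\E_{\omega\sim U}\|A^\omega_\delta-\Low_\delta\|^2\le R^{c_0}B^{-t/2}.
\]
It follows that
\begin{align*}
\Big\|\E[\one(\cE)A^\omega_\delta]-\E_{\omega\sim U}A^\omega_\delta\Big\|
&\le R^{-5}+\big\|\E[(1-\one(\cE))\Low_\delta]\big\|+\Big\|\E_{\omega\sim U}[\Low_\delta-A^\omega_\delta]\Big\|\\
&\le R^{-5}+\sqrt{\eta R^{c_0}}+\sqrt{R^{c_0}B^{-t/2}}\le3R^{-5}.
\end{align*}
By the first part of Lemma~\ref{lem:weights}, $\Gamma[\bA^\omega]$ is a linear combination of such matrices $A^\omega_\delta$. The coefficients do not depend on $\omega$, and their absolute values sum to at most $K^{2K}\le R^2$. By \eqref{eq:true}, the error for $\Gamma$ is at most $3R^{-3}\le1/R$. \qed

\subsection{Proof of Claim~\ref{clm:second}}

Fix $\bw$ and reveal the buckets of its letters one at a time. There are at most $2K$ letters, so we may assume $u\le2K$. If $u$ letters collide, then at least $\lceil u/2\rceil$ letters land in a bucket that is already occupied. This has probability at most
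\[
2^{2K}(2K/B)^{\lceil u/2\rceil}\le R^{O(1)}B^{-u/2}.
\]
Under $U$ the functions $h$ and $\sigma$ are independent. Thus $\E\|X\|^2=\sum_{\bw,\bw'}\Gamma(\bw,\bw')\langle A_J(\bw),A_J(\bw')\rangle$, where
\[
\Gamma(\bw,\bw'):=\one(\bw_V=\bw'_V)\cdot\E_h[\psi(\bw,h)\psi(\bw',h)]\cdot\E_\sigma[\sigma(\bw)\sigma(\bw')].
\]
Each factor depends only on the pattern of $(\bw,\bw')$, and the last one vanishes unless this word is even. So $\Gamma$ is an even weight on at most four copies of $I$, with $\max|\Gamma|\le R^{O(1)}B^{-u/2}$. The quantity $\E\|X\|^2$ is a sum of at most $W^4$ entries of $\sum\Gamma(\bw,\bw')A_J(\bw)\otimes A_J(\bw')$. The second part of Lemma~\ref{lem:weights} finishes the proof. \qed

\subsection{Proof of Claim~\ref{clm:stop}}

Let $\nu:=\max\{1,\cN(\bA^\omega)\}$. The difference $A^\omega_\delta-\Low_\delta$ is the sum over the words with $\kappa\ge t$. Group these words by the shortest prefix $I'$ of $I$ on which $\kappa\ge t$, and put $I'':=I\setminus I'$. If $I''$ is empty, the group sums to $\Stop_\delta$.

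Otherwise, membership in the group puts no condition on the letters in $I''$. Consider the closed blocks that meet both $I'$ and $I''$. The word $h(\bi)$ fits $(\delta,\bc)$ exactly when its two parts fit the restricted diagrams for some choice of buckets for these blocks, and this choice is unique. Hence the group sums to the product of $\Stop_{\delta|_{I'}}$ and $A^\omega_{\delta|_{I''}}$, summed over those buckets and over the middle matrix index. By Fact~\ref{fact:network}, its norm is at most $\theta\nu$.

There are at most $K$ groups, so $\|A^\omega_\delta-\Low_\delta\|\le K\theta\nu$ for every $\delta$. This gives $\nu\le\lambda+K\theta\nu\le\lambda+\nu/2$. Therefore $\nu\le2\lambda$, and the claim follows. \qed

\subsection{Proof of Claim~\ref{clm:norms}}

Fix a diagram $\delta$ on $I$ and a set $\mu$ of its blocks. Let $F$ be the part of $\Low_\delta$, or of $\Stop_\delta$, that comes from words whose set of mixed blocks is exactly $\mu$. Put $u:=0$ in the first case and $u:=t$ in the second. There are at most $2^K$ choices of $\mu$. By the triangle inequality, it suffices to show that with probability at least $1-\eta$, all these arrays satisfy
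\begin{equation}\label{eq:goal}
\|F\|^2\le R^{O(1)}\eta^{-1}B^{-u/4}.
\end{equation}

Let $Y$ be the union of the blocks in $\mu$, and from now on call the other blocks pure. A pure block is also pure in every prefix, so its letter has no effect on any value of $\kappa$. The words in $F$ are therefore obtained by choosing an arbitrary letter $i_b$ for each pure block $b$ and, separately, a word $\bi_Y$ from a certain set $\mathcal T\subseteq[m]^Y$. Membership in $\mathcal T$ depends only on the pattern. Each word in $\mathcal T$ has at least $u$ and at most $t+1$ letters. In particular,
\begin{equation}\label{eq:count}
|\mathcal T|\le K^Km^{t+1}\le RB^{4t}.
\end{equation}

\paragraph{Squaring the norm.} Call the open pure blocks \emph{links}. Summing over the buckets of the open blocks gives
\begin{equation}\label{eq:square}
\|F\|^2=\sum_{\bi,\bi'}\phi(\bi_Y,\bi'_Y,h)\prod_{\text{links }b}\one\big(h(i_b)=h(i'_b)\big)\cdot\sigma(\bi)\sigma(\bi')\,\langle A_I(\bi),A_I(\bi')\rangle.
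\end{equation}
Here $\bi$ and $\bi'$ range over the words just described. The factor $\phi\in\{0,1\}$ checks that $h(\bi)$ and $h(\bi')$ are constant on each block in $\mu$, and that they agree on the open blocks in $\mu$.

A link $b$ is \emph{active} if $i_b\ne i'_b$. Closed pure blocks and inactive links contribute the sign $+1$ and put no condition on $h$. So a term of \eqref{eq:square} depends on $\omega$ only at the letters on $Y$ and the letters of the active links.

We say that a link \emph{starts} in a subinterval $H\subseteq I$ if its first position lies in $H$. Let $\alpha(H)$ be the number of distinct letters among the $i_b$ and $i'_b$, over the active links $b$ that start in $H$. This number is determined by the pattern of $(\bi_H,\bi'_H)$. It grows by $0$, $1$ or $2$ when $H$ is extended by one position. Call $H$ \emph{light} if $\alpha(H)<33t$. Call it \emph{full} if it is not light but all its proper prefixes are. In both cases $\alpha(H)\le34t$.

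\paragraph{The terms in which $I$ is light.} Let $Z$ be the sum of these terms in \eqref{eq:square}. Its degree is at most $2(t+1)+33t-1\le36t$, so $\E Z^2$ is the same as under $U$. The inner product of two $W\times W$ matrices is a sum of $W^2$ fixed entries of their tensor product. Thus $Z$ is a sum of $W^2$ entries of a matrix of the form in Claim~\ref{clm:second}, with two copies of $I$ and $V=\varnothing$. When $\phi=1$, the letters of $\bi_Y$ all collide, and there are at least $u$ of them. Therefore
\begin{equation}\label{eq:Z}
\E Z^2\le R^{O(1)}B^{-u/2}.
\end{equation}

\paragraph{The arrays for the pieces.} For a subinterval $H\subseteq I$, let $V_H$ consist of the positions of $H$ that lie in $Y$ or in a pure block not contained in $H$. For a type $\tau\in\{\mathrm{light},\mathrm{full}\}$ and $\bv,\bv'\in[m]^{V_H}$, define
\[
X^\tau_H(\bv,\bv'):=\sum_{\bi,\bi'}\ \prod_{\substack{\text{links }b\\ \text{starting in }H}}\one\big(h(i_b)=h(i'_b)\big)\cdot\sigma(\bi)\sigma(\bi')\,A_H(\bi)\otimes A_H(\bi').
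\]
The sum is over the pairs of words on $H$ that extend $(\bv,\bv')$, are constant on $b\cap H$ for every pure block $b$, and give $H$ the type $\tau$.

In each entry, the signs at the positions of $V_H$ form a common factor $\sigma(\bv)\sigma(\bv')$, which disappears on squaring. Every other position lies in a pure block contained in $H$, and such a block is either closed or a link starting in $H$. Apart from the common factor, a term thus depends on $\omega$ only at the letters counted by $\alpha(H)$. So $\|X^\tau_H\|^2$ has degree at most $68t$, and its mean is the same as under $U$.

These arrays have the form in Claim~\ref{clm:second}, with two copies of $H$. In a nonzero term, every letter counted by $\alpha(H)$ collides with another letter of the pair of words. Hence
\begin{equation}\label{eq:X}
\E\|X^{\mathrm{light}}_H\|^2\le R^{O(1)},\qquad\E\|X^{\mathrm{full}}_H\|^2\le R^{O(1)}B^{-33t/2}.
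\end{equation}

There are $R^{O(1)}$ choices of $I$, $\delta$, $\mu$, $u$, $H$ and $\tau$. Apply Markov's inequality to \eqref{eq:Z} and \eqref{eq:X}, and take a union bound. For some $\Delta=R^{O(1)}/\eta\ge1$, with probability at least $1-\eta$, all of these choices satisfy
\begin{equation}\label{eq:event}
Z^2\le\Delta B^{-u/2},\qquad\|X^{\mathrm{light}}_H\|^2\le\Delta,\qquad\|X^{\mathrm{full}}_H\|^2\le\Delta B^{-33t/2}.
\end{equation}
We assume \eqref{eq:event} from now on. If $c_0$ is large enough, then $\Delta\le R^{c_0}/\eta\le B^t$. So every full array has norm at most $1$.

\paragraph{The terms in which $I$ is not light.} For each such pair of words, cut off the shortest prefix of $I$ that is not light. Repeat on the rest of $I$ until what remains is light or empty. This gives the unique partition of $I$ into consecutive intervals $H_1,\dots,H_d$ that are all full, except that $H_d$ may be light when $d\ge2$. There are at most $2^K$ possible partitions with their types $\tau_1,\dots,\tau_d$.

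Fix one of them, and fix $\bi_Y,\bi'_Y\in\mathcal T$. The factor $\phi$ is now a constant in $\{0,1\}$. The condition that $H_e$ has type $\tau_e$ involves only positions in $H_e$, and each link starts in exactly one $H_e$. Consider the matrix product
\[
X^{\tau_1}_{H_1}X^{\tau_2}_{H_2}\cdots X^{\tau_d}_{H_d},
\]
with the letters on $Y$ fixed, summed over the pairs $(i_b,i'_b)$ for the pure blocks $b$ that meet more than one $H_e$. The corresponding terms of \eqref{eq:square} add up to $\phi$ times a sum of $W^2$ entries of this matrix.

Each summed pair $(i_b,i'_b)$ indexes at least two factors, and so does each inner matrix index. Each factor is a subarray of $X^{\tau_e}_{H_e}$. By Fact~\ref{fact:network} and \eqref{eq:event}, the sum of these terms has absolute value at most
\[
W\prod_{e=1}^d\|X^{\tau_e}_{H_e}\|\le W\cdot\Delta^{1/2}B^{-33t/4}\cdot\Delta^{1/2}.
\]
Here we used that the first piece is full, that the other full pieces have norm at most $1$, and that at most one piece is light.

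Summing over the partitions and over $\bi_Y,\bi'_Y$, and using \eqref{eq:count}, we obtain
\[
\big|\|F\|^2-Z\big|\le2^K\cdot R^2B^{8t}\cdot W\Delta B^{-33t/4}\le R^{O(1)}\Delta B^{-t/4}.
\]
Since $|Z|\le\Delta B^{-u/4}$ and $u\le t$, this proves \eqref{eq:goal}. \qed

\end{document}
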